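\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[textwidth=16cm,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}
\let\div\relax
\DeclareMathOperator{\div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\PR}{\mathbb{R}\mathrm{P}^2}
\newcommand{\n}{\mathbf{n}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathscr{H}}
\renewcommand{\d}{\mathrm{d}}

\title{Smooth, non-crossing disclination lines\\ for minimisers of nearly quadratic energies}
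\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minimisers of the $p$-energy with values in the real projective plane, a model for nematic liquid crystals with line defects. There is an absolute constant $p_0<2$ such that, for $p_0<p<2$, the singular set in three dimensions is the disjoint union of a smooth embedded curve and a locally finite set. Thus, line defects have no crossings and no corners, and point defects do not accumulate on them. In higher dimensions, the non-orientable singular set is smooth outside a set of codimension four if $p_0<p<2$, and outside a set of codimension three for every $1<p<2$.
\end{abstract}

\section{Introduction}

The molecules of a nematic liquid crystal share, locally, a preferred axis, but no preferred sense along it. The state of a sample $\Omega\subseteq\R^3$ is therefore described by a line field $u\colon\Omega\to\PR=\SS^2/\{\pm1\}$. The fields seen in experiments are singular at points and along curves, called disclination lines, around which the axis typically makes half a turn. A disclination line has infinite Dirichlet energy, which is one reason for considering energies of subquadratic growth \cite{BB,CMS}. The simplest one is
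\begin{equation}\label{energy}
 I_p(u):=\int_\Omega|\nabla u|^p,\qquad 1<p<2 .
\end{equation}
We give $\PR$ the metric induced by the unit sphere. The usual embedding $\pm\n\mapsto\n\otimes\n-\mathbf I/3$ only changes $I_p$ by a constant factor.

Let $\Omega\subseteq\R^d$ be open, $d\geq3$. By a \emph{minimiser} we mean a map $u\in W^{1,p}_{\mathrm{loc}}(\Omega,\PR)$ whose energy cannot be decreased by a compactly supported perturbation. By \cite{HL87,Lu88}, a minimiser is locally of class $C^{1,\alpha}$ outside a relatively closed singular set $S(u)$ of dimension at most $d-2$. We denote by $\Sigma(u)\subseteq S(u)$ the set of \emph{non-orientable} points, that is, those with no neighbourhood on which $u$ lifts to a $W^{1,p}$-map into $\SS^2$.

For $d=3$, Canevari and Orlandi \cite[Theorem~1]{CO} proved that $\Sigma(u)$ has dimension one in every ball that it meets, and that $S(u)\setminus\Sigma(u)$ is locally finite in $\Omega\setminus\Sigma(u)$. This leaves room for lines that cross, have corners or accumulate, and for point defects that accumulate on a line. We show that none of this happens when $p$ is close to~$2$.

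Write $x=(y,z)\in\R^2\times\R^{d-2}$ and $y=\rho(\cos\theta,\sin\theta)$, and set
\begin{equation}\label{planar}
 u_0:=\pm\n_0,\qquad \n_0:=\big(\cos(\theta/2),\,\sin(\theta/2),\,0\big).
\end{equation}
A \emph{planar disclination} is a map obtained from $u_0$ by orthogonal transformations of the domain and of the target. Its singular set is its \emph{axis}. A \emph{tangent map} of $u$ at $x$ is a limit of $u(x+r_k\,\cdot)$ with $r_k\to0$.

\begin{theorem}\label{th:main}
There is an absolute constant $p_0\in(1,2)$ with the following property. Let $p_0<p<2$ and let $u$ be a minimiser on an open set $\Omega\subseteq\R^3$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\Sigma(u)$ is a relatively closed, embedded, one-dimensional $C^\infty$ submanifold of $\Omega$ without boundary (possibly empty or disconnected);
\item at every point of $\Sigma(u)$ the tangent map is unique and is a planar disclination;
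\item $S(u)\setminus\Sigma(u)$ is locally finite in the whole of $\Omega$.
\end{enumerate}
\end{theorem}

This is the case $d=3$ of the next result. Let $\Sigma_*(u)$ be the set of points at which at least one tangent map is a planar disclination.

\begin{theorem}\label{th:alld}
Let $d\geq3$, $1<p<2$, and let $u$ be a minimiser on $\Omega\subseteq\R^d$.
\begin{enumerate}[label=(\roman*)]
\item The set $\Sigma_*(u)$ is relatively open in $S(u)$, is a dense subset of $\Sigma(u)$, and is an embedded $C^\infty$ submanifold of dimension $d-2$. The tangent map is unique at each of its points.
\item The set $S(u)\setminus\Sigma_*(u)$ has Hausdorff dimension at most $d-3$. It is locally finite in $\Omega$ if $d=3$.
\item Let $p>p_0$. Then $\Sigma(u)\setminus\Sigma_*(u)$ is empty if $d=3$, is locally finite in $\Omega$ if $d=4$, and has Hausdorff dimension at most $d-4$ if $d\geq5$.
\end{enumerate}
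\end{theorem}

The constant $p_0$ comes from a compactness argument and is not explicit. We have not been able to decide whether Theorem~\ref{th:main} holds for all $1<p<2$. By Theorem~\ref{th:alld}, it can fail only at a locally finite set of points.

Minkowski bounds and rectifiability for the singular set of a minimising $p$-harmonic map are known from \cite{NVV,Ve}. Bulanyi, Van Schaftingen and Van Vaerenbergh \cite{BVV} showed that, as $p\to2$, the energy concentrates on a mass-minimising union of segments. Their result concerns the limit, and does not describe $S(u)$ for a fixed $p$. For other problems with singular curves, descriptions by H\"older arcs with isolated crossings were obtained by Hardt and Lin \cite{HL90} and by Alper, Hardt and Lin \cite{AHL}; see also \cite{Mi}. Simon \cite{Si93} proved $C^{1,\alpha}$ regularity for cylindrical singularities of minimal submanifolds, and Halavati and Spolaor \cite{HS} recently upgraded such results to analyticity. They also treat harmonic maps, with $p=2$, assuming excess decay. The exponent $d-4$ in Theorem~\ref{th:alld} agrees with Federer's bound \cite{Fe} for area-minimising chains modulo two of dimension $d-2$. In this respect, our result is a codimension-two counterpart of the regularity of nonlocal minimal surfaces for $s$ close to one \cite{CV}.

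The main point is the classification of three-dimensional tangent maps. A reconnection argument shows that such a map has at most two singular rays. As $p\to2$, tangent maps with two rays converge to harmonic maps from the twice punctured sphere, which are governed by the sinh-Gordon equation. We show that the energy of a non-planar solution exceeds that of the planar one by at least $16\sqrt2\,\pi>22.6\,\pi$. On the other hand, an explicit competitor shows that the excess is less than $22.5\,\pi$ for a limit of minimisers.

Several ingredients adapt known ideas. Moving the vertex of a cone, and averaging over M\"obius deformations of the target, come from Brezis, Coron and Lieb \cite{BCL}. Here the pole of the deformation is itself a line field, which makes the construction available for non-orientable maps. The lower bound uses the classical Bianchi--B\"acklund transformation at a resonance point, which produces the bubbletons of \cite{SW}; see also \cite{Ki}. For the regularity of $\Sigma_*(u)$ we combine the flatness argument of \cite{HL90,Mi} with the blow-up approach to Schauder estimates \cite{Si97}. A flux condition on the axis is needed, as in \cite{Si93,HS}.

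Section~\ref{sect:reg} deals with the regularity of $\Sigma_*(u)$, for any $p$ and $d$. In Section~\ref{sect:cones} we classify the tangent maps and prove Theorems~\ref{th:main} and~\ref{th:alld}.

\numberwithin{equation}{section}
\numberwithin{definition}{section}
\numberwithin{theorem}{section}

\section{Regularity near a planar disclination}\label{sect:reg}

In this section $d\geq3$ and $p\in(1,2)$ are fixed. Throughout the paper,
\[
 \eps:=2-p,\qquad \Theta_u(x,r):=r^{p-d}\int_{B_r(x)}|\nabla u|^p ,
\]
and a \emph{cone} is a $0$-homogeneous minimiser on $\R^d$. We use the following standard facts; see \cite{HL87,Lu88,Lu93,NVV}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} For a minimiser, $\Theta_u(x,r)$ is non-decreasing in $r$. Its limit $\Theta_u(x)$ as $r\to0$, the density, is positive exactly on $S(u)$. A minimiser on $\R^d$ with $\Theta_u(0,\cdot)$ constant is a cone. Tangent maps at $x$ exist, and are cones with density $\Theta_u(x)$ at the origin.
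\item\label{F2} A sequence of minimisers with locally bounded energy has a subsequence $u_k$ that converges strongly in $W^{1,p}_{\mathrm{loc}}$ to a minimiser $u$. The convergence holds in $C^1_{\mathrm{loc}}$ outside $S(u)$, and $\limsup_k\Theta_{u_k}(x_k)\leq\Theta_u(x)$ if $x_k\to x$.
\item\label{F3} The \emph{spine} $\{x\colon\Theta_v(x)=\Theta_v(0)\}$ of a cone $v$ is the linear space of translations that leave $v$ invariant. The restriction of $v$ to the orthogonal complement of any subspace of the spine is minimising. The tangent maps of $v$ at $x\neq0$ contain $x$ in their spine. For any minimiser, the points at which no tangent map has a spine of dimension greater than $j$ form a set of Hausdorff dimension at most $j$.
\end{enumerate}
We write $\Theta_0:=\Theta_{u_0}(0)$. Outside $S(u)$, a local lifting $\n$ of $u$ solves
\begin{equation}\label{EL}
 \div(|\nabla\n|^{p-2}\nabla\n)+|\nabla\n|^p\,\n=0 .
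\end{equation}
This system is strongly elliptic where $\nabla\n\neq0$. There, $\n$ is smooth and the convergence in \ref{F2} is smooth. Minimality with respect to localised rotations of the target and to inner variations shows that, for each $a\in\R^3$ and each $i$, the vector fields with components
\begin{equation}\label{currents}
 J_j=|\nabla\n|^{p-2}(\n\times\partial_j\n)\cdot a,\qquad
 J_j=|\nabla\n|^p\delta_{ij}-p|\nabla\n|^{p-2}\partial_i\n\cdot\partial_j\n
\end{equation}
are divergence-free in $\mathscr D'(\Omega)$. They do not depend on the choice of lifting.

\begin{theorem}\label{th:reg}
\begin{enumerate}[label=(\roman*)]
\item Suppose that minimisers $u_k$ converge to $u$, and that points $x_k\in S(u_k)$ converge to $x\in\Sigma_*(u)$. Then $x_k\in\Sigma_*(u_k)$ for large $k$. In particular, $\Sigma_*(u)$ is relatively open in $S(u)$.
\item $\Sigma_*(u)$ is an embedded $C^\infty$ submanifold of dimension $d-2$, and the tangent map is unique at each of its points.
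\end{enumerate}
\end{theorem}

The main step is the following proposition. We denote by $\delta(x)$ the distance from $x$ to the singular set of the map under consideration.

\begin{prop}\label{prop:C1}
Let $0<\alpha<1$, and let $u_k$ be minimisers on balls exhausting $\R^d$, with $u_k\to u_0$. For large $k$, the set $S(u_k)\cap B_{1/2}$ is a $C^{1,\alpha}$ submanifold of dimension $d-2$ contained in $\Sigma_*(u_k)$, and local liftings of $u_k$ satisfy
\begin{equation}\label{grad}
 1/4\leq\delta\,|\nabla\n|\leq1,\qquad|\nabla^l\n|\leq C_l\,\delta^{-l}\qquad\text{in }B_2\setminus S(u_k).
\end{equation}
Moreover, if $e$ is a unit tangent vector to $S(u_k)$ at $Z\in B_{1/2}$ and $r$ is small, then
\begin{equation}\label{tilt}
 |\nabla^l\partial_e\n|\leq C_l\,r^\alpha\delta^{-1-l}\qquad\text{in }B_r(Z),\text{ for all }l\geq0 .
\end{equation}
\end{prop}

We need three lemmas.

\begin{lemma}\label{lem:basic}
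\begin{enumerate}[label=(\roman*)]
\item A cone whose spine has dimension at least $d-2$ is constant or a planar disclination.
\item For any minimiser, $S(u)\setminus\Sigma_*(u)$ has dimension at most $d-3$, and $\Sigma(u)$ is the relative closure of $\Sigma_*(u)$. In particular, $\Theta_u\geq\Theta_0$ on $\Sigma(u)$.
\item If minimisers $u_k$ converge to a planar disclination, then $S(u_k)$ and $\Sigma(u_k)$ converge to its axis, locally in Hausdorff distance.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After a rotation, the cone depends on $\theta$ only. By \eqref{EL}, it is a closed geodesic with constant speed $k/2$, where $k\geq0$ is an integer. If $k\geq1$, the second variation in the direction normal to the geodesic gives
\[
 \int_{\R^2}\rho^{\eps}\Big(|\nabla\psi|^2-\frac{k^2}{4\rho^2}\psi^2\Big)\geq0
\]
for $\psi$ compactly supported in $\{\rho>0\}$ with $\psi(\rho,\theta+2\pi)=(-1)^k\psi(\rho,\theta)$. Take $\psi=\eta(\rho)$ if $k$ is even and $\psi=\eta(\rho)\cos(\theta/2)$ if $k$ is odd. The infimum of $\int\eta'^2\rho^{1+\eps}\,\d\rho/\int\eta^2\rho^{\eps-1}\,\d\rho$ is $\eps^2/4$. Hence $k^2\leq\eps^2$ in the first case and $k^2\leq1+\eps^2$ in the second, so $k=1$.

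(ii), (iii) The dimension bound follows from (i) and \ref{F3}. If a ball $B$ misses $\Sigma_*(u)$, then $S(u)\cap B$ has dimension at most $d-3$, so $B\setminus S(u)$ is simply connected. Thus $u$ lifts on $B\setminus S(u)$, and the lifting belongs to $W^{1,p}_{\mathrm{loc}}(B)$ because $\HH^{d-1}(S(u))=0$.

Now let $u_k$ converge to a planar disclination. By \ref{F2}, any given ball centred on the axis contains, for large $k$, a tubular neighbourhood of a circle on which $u_k$ is $C^1$ and non-orientable. So $u_k$ has no $W^{1,p}$ lifting on that ball, and the ball meets $\Sigma_*(u_k)$. Applied to blow-up sequences, this gives $\Sigma_*(u)\subseteq\Sigma(u)$. The remaining claims follow from these observations and \ref{F2}.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $u_k$ be as in Proposition~\ref{prop:C1}, and let $Z_k\in S(u_k)$ and $r_k>0$ be bounded sequences. Then a subsequence of $u_k(Z_k+r_k\,\cdot)$ converges to a planar disclination.
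\end{lemma}

\begin{proof}
There is $\eta>0$ such that any cone $v$ with density $\Theta_0$, at $L^p(B_1)$-distance at most $\eta$ from a planar disclination, is itself planar. Indeed, by \ref{F2}, $v$ is non-orientable on the boundaries of an open family of discs normal to the axis. Each of these discs meets $S(v)$, so $\HH^{d-2}(S(v))>0$. Then $\HH^{d-2}(\Sigma_*(v))>0$. As $\Sigma_*(v)$ lies in the spine, Lemma~\ref{lem:basic}(i) applies.

Suppose that $Z_k\in\Sigma(u_k)$, and let $r_k\leq\bar r$. For each $R>0$,
\[
 \Theta_0\leq\Theta_{u_k}(Z_k,Rr_k)\leq\Theta_{u_k}(Z_k,R\bar r)\to\Theta_0 .
\]
Hence every limit is a cone with density $\Theta_0$, for any choice of $r_k\leq\bar r$. The $L^p(B_1)$-distance from $u_k(Z_k+r\,\cdot)$ to the set of planar disclinations is continuous in $r$, and tends to zero for $r=\bar r$. By the first paragraph, for large $k$ it never equals $\eta$ on $(0,\bar r]$. So it stays below $\eta$, and all limits are planar.

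Finally, $Z_k\in\Sigma(u_k)$ for large $k$. Otherwise, let $Z_k'\in\Sigma(u_k)$ be nearest to $Z_k$, and rescale about $Z'_k$ by $|Z_k-Z_k'|$. The limit is planar. By Lemma~\ref{lem:basic}(iii), the rescaled points $Z_k$ converge to a point that lies on the axis and is at distance one from it, which is absurd.
\end{proof}

We turn to the linearised problem. Let $\e_1:=2\partial_\theta\n_0$ and $\e_2:=(0,0,1)$. A \emph{Jacobi field} is a solution $V=g\,\e_1+f\,\e_2$, on $\{\rho>0\}$, of the linearisation of \eqref{EL} at $\n_0$, with $g$ periodic and $f$ antiperiodic in $\theta$. The second variation is a multiple of
\[
 \int\rho^\eps\Big(g_\rho^2+\frac{p-1}{\rho^2}g_\theta^2+|\nabla_zg|^2+|\nabla f|^2-\frac{f^2}{4\rho^2}\Big).
\]
Thus each Fourier coefficient $\varphi=g_j$ ($j\in\Z$) or $\varphi=f_j$ ($j\in\frac12+\Z$) solves
\begin{equation}\label{mode}
 \varphi_{\rho\rho}+\frac{1+\eps}{\rho}\varphi_\rho+\Delta_z\varphi=\frac{\Lambda}{\rho^2}\varphi,
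\end{equation}
where $\Lambda=(p-1)j^2$ for $g_j$ and $\Lambda=j^2-\frac14$ for $f_j$.

\begin{definition}
A \emph{current} is one of the vector fields $\J$ in \eqref{currents}, with $i\in\{1,2\}$ in the second case. A Jacobi field $V$ is \emph{balanced} if, for each current, the flux of its linearisation $\J'[V]$ through the circle $\{|y|=\rho\}\times\{z\}$ tends to zero as $\rho\to0$, as a tempered distribution in $z$.
\end{definition}

To check this condition we use the identity
\begin{equation}\label{flux}
 \int_{|y|=\rho}\J^y\cdot\frac{y}{|y|}=-\div_z\int_{|y|<\rho}\J^z\,\d y ,
\end{equation}
valid for any locally integrable, divergence-free field $\J=(\J^y,\J^z)$ that is smooth near $\{|y|=\rho\}$.

\begin{lemma}\label{lem:Liouville}
Let $V$ be a balanced Jacobi field such that
\[
 |V|\leq C\rho^{-1}\big((1+|x|)^\alpha+|\log\rho|\big)
\]
for some $\alpha\in(0,1)$. Then $V=a\cdot\nabla_y\n_0$ for a constant $a\in\R^2$.
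\end{lemma}

\begin{proof}
Let $\hat\rho,\hat\theta$ be the polar frame. The radial components of the two families of linearised currents are
\[
 (2\rho)^\eps(g_\rho\e_2-f_\rho\e_1)\qquad\text{and}\qquad p(2\rho)^{1-p}\big(\rho^{-1}g_\theta\,\hat\rho-g_\rho\,\hat\theta\big).
\]
Set $\nu:=(\Lambda+\eps^2/4)^{1/2}$. Note that $\Lambda=0$ for $g_0$ and $f_{\pm1/2}$, that $\Lambda=p-1$ and $\nu=p/2$ for $g_{\pm1}$, and that $\Lambda>p-1$ for all other modes. As $\rho\to0$ we have, in the sense of tempered distributions,
\begin{equation}\label{bc}
\begin{aligned}
 \rho^{1+\eps}\varphi_\rho&\to0&&\text{if }\Lambda=0,\\
 \rho^{1-p}(\rho\varphi)_\rho&\to0&&\text{if }\Lambda=p-1,\\
 \rho^{\nu+\eps/2}\varphi&\to0&&\text{if }\Lambda>p-1 .
\end{aligned}
\end{equation}
The first two lines say that $V$ is balanced. The third follows from the growth bound, since $\nu+\eps/2>1$ in that case.

Take the Fourier transform of \eqref{mode} in $z$. On $\{\zeta\neq0\}$,
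\[
 \hat\varphi(\rho,\zeta)=\rho^{-\eps/2}\big(b_1(\zeta)I_\nu(\rho|\zeta|)+b_2(\zeta)K_\nu(\rho|\zeta|)\big),
\]
where $I_\nu,K_\nu$ are the modified Bessel functions and $b_1,b_2$ are distributions. Up to a constant, $b_1$ is $\rho^{1+\eps}$ times the Wronskian of $\hat\varphi$ and $\rho^{-\eps/2}K_\nu(\rho|\zeta|)$. Since $\varphi$ and $\varphi_\rho$ have polynomial growth, letting $\rho\to\infty$ gives $b_1=0$.

Recall that $(s^{\pm\nu}K_\nu)'=-s^{\pm\nu}K_{\nu\mp1}$, that $K_{-\nu}=K_\nu$, and that $s^\nu K_\nu(s)$ has a positive limit at $0$ for $\nu>0$. So, in each of the three cases, the expression in \eqref{bc} evaluated on $\rho^{-\eps/2}K_\nu(\rho|\zeta|)$ converges to a non-zero multiple of a power of $|\zeta|$, smoothly on $\{\zeta\neq0\}$. Hence $b_2=0$.

Therefore $\varphi$ is a polynomial in $z$. As $\alpha<1$, it is independent of $z$, and $\varphi=c_+\rho^{\nu-\eps/2}+c_-\rho^{-\nu-\eps/2}$. Decay as $\rho\to\infty$ gives $c_+=0$, and \eqref{bc} gives $c_-=0$ unless $\Lambda=p-1$. What remains is a combination of $\rho^{-1}\cos\theta\,\e_1$ and $\rho^{-1}\sin\theta\,\e_1$.
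\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C1}]
\emph{Step 1: consequences of flatness.} Write $u=u_k$ and $S=S(u_k)$. By Lemma~\ref{lem:flat}, for large $k$ the rescalings of $u$ about points of $S\cap B_3$, at all scales up to $3$, are as close as we wish to planar disclinations. The closeness is smooth away from the axis, and the rescaled set $S$ is close to the axis. This gives \eqref{grad}.

For a small fixed $\vartheta$, each set $S\cap B_r(Z)$ is covered by $C\vartheta^{2-d}\leq\vartheta^{2-d-\eps/2}$ balls of radius $\vartheta r$ centred on $S$. By iteration,
\begin{equation}\label{volume}
 |\{\delta<s\}\cap B_r(Z)|\leq Cr^d(s/r)^{2-\eps/2}\qquad\text{for }Z\in S\cap B_1,\ s\leq r\leq1 .
\end{equation}
Next, let $x,x'\in B_1\setminus S$, with $r:=|x-x'|+\delta(x)+\delta(x')$ small. They can be joined by a \emph{chain} of points $x_i\in B_{Cr}(x)$ with
\[
 |x_{i+1}-x_i|\leq\delta(x_i)/10,\qquad\delta(x_i)\geq\min\{\delta(x),\delta(x')\}/C,
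\]
and with at most $C$ of the numbers $\delta(x_i)$ in each dyadic interval. To build it, move away from $S$ one dyadic scale at a time, starting from each of the two points. Then join the two paths at scale $r$, which is possible because a plane of codimension two does not disconnect.

For $x\in B_1\setminus S$ define
\[
 \kappa(x):=\min_L\ \delta(x)\sup_{B_{\delta(x)/2}(x)}|\nabla_Lu| ,
\]
where $L$ ranges over the $(d-2)$-dimensional subspaces and $\nabla_L$ is the gradient along $L$. Let $L(x)$ attain the minimum. As $k\to\infty$, $\sup\kappa\to0$, and $L(x)$ is close to the axis of the disclination that approximates $u$ at scale $\delta(x)$. In particular, $\delta(x)\sup_{B_{\delta(x)/4}(x)}|\partial_eu|\geq|e|/C$ for $e\perp L(x)$. It follows that
\begin{equation}\label{neigh}
 |L(x)-L(x')|\leq C(\kappa(x)+\kappa(x'))\qquad\text{if }|x-x'|\leq\delta(x)/10 .
\end{equation}

\emph{Step 2: decay of $\kappa$.} We claim that, for large $k$ and all $\tau>0$,
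\begin{equation}\label{decay}
 \sup_{x\in B_1\setminus S}\kappa(x)\Big(\frac{1-|x|}{\max\{\delta(x),\tau\}}\Big)^\alpha\leq1 .
\end{equation}
The supremum is finite. Suppose that it exceeds $1$ along a subsequence, for some $\tau=\tau_k$, and let $x_k$ attain at least half of it. Put $\kappa_k:=\kappa(x_k)$ and $\delta_k:=\delta(x_k)$. Since $\kappa_k\to0$, we have $\delta_k/(1-|x_k|)\to0$. Moreover,
\begin{equation}\label{doubling}
 \kappa(x)\leq4\kappa_k\max\{1,\delta(x)/\delta_k\}^\alpha\qquad\text{if }|x-x_k|\leq(1-|x_k|)/2 .
\end{equation}
Rescale $u_k$ by $\delta_k$ about a singular point nearest to $x_k$, and rotate so that $L(x_k)=\{y=0\}$. Up to a subsequence and an isometry of the target, the resulting maps $\pm\n_k$ converge to $u_0$. Summing \eqref{neigh} along chains, and using \eqref{doubling} and \eqref{grad}, we obtain
\begin{equation}\label{growth}
 |\nabla_z\n_k|\leq C\kappa_k\,\delta^{-1}\big((1+|x|)^\alpha+|\log\delta|\big)
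\end{equation}
on balls exhausting $\R^d$. The field $\kappa_k^{-1}\partial_{z_l}\n_k$ solves the linearisation of \eqref{EL} at $\n_k$. So a subsequence converges, smoothly off the axis, to a Jacobi field $V_l$ with the growth required in Lemma~\ref{lem:Liouville}.

Let us check that $V_l$ is balanced. Fix $\rho<1/2$. On a bounded part of $\{|y|<\rho\}$ we have $\delta<2\rho$ for large $k$, and every current of $\n_k$ satisfies $|\J^z|\leq C\delta^{1-p}|\nabla_z\n_k|$. By \eqref{volume} and \eqref{growth},
\[
 \limsup_{k\to\infty}\ \kappa_k^{-1}\int_{\{|y|<\rho,\ |z-z_0|<1\}}|\J^z|\leq C(1+|z_0|)\rho^{\eps/4}\qquad\text{for all }z_0 .
\]
Differentiate \eqref{flux} with respect to $z_l$, divide by $\kappa_k$ and let $k\to\infty$. The left-hand side converges to the flux of $\J'[V_l]$, which is therefore $O(\rho^{\eps/4})$ as a tempered distribution.

Lemma~\ref{lem:Liouville} gives $V_l=a_l\cdot\nabla_y\n_0$. Hence the derivatives $(\partial_{z_l}-\kappa_ka_l\cdot\nabla_y)\n_k$ are $o(\kappa_k)$ locally off the axis. The subspace spanned by these $d-2$ directions contradicts the definition of $\kappa_k$. This proves \eqref{decay}, and so $\kappa\leq C\delta^\alpha$ in $B_{3/4}$.

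\emph{Step 3: conclusion.} Summing \eqref{neigh} along chains again, we find that $L(x)$ has a limit $L(Z)$ as $x\to Z\in S\cap B_{2/3}$, and $|L(x)-L(Z)|\leq C|x-Z|^\alpha$ for $x$ near $Z$. So $L$ is $\alpha$-H\"older on $S$, and \eqref{tilt} holds with $l=0$ for unit vectors $e\in L(Z)$. It holds for all $l$ by interior estimates for the linearised system. In particular, all tangent maps at $Z$ are invariant along $L(Z)$, and $Z\in\Sigma_*(u)$.

The function $1/|\nabla u|$, extended by zero on $S$, is continuous and comparable to $\delta$. By \eqref{tilt}, its derivatives along $L(Z)$ are bounded by $Cr^\alpha$ in $B_r(Z)\setminus S$. Let $Z'\in S\cap B_r(Z)$, and write $Z'-Z=e+e'$ with $e\in L(Z)$ and $e'\perp L(Z)$. Moving from $Z'$ to $Z+e'$ gives $\delta(Z+e')\leq Cr^{1+\alpha}$. Flatness at scale $|e'|$ gives $\delta(Z+e')\geq|e'|/2$. Therefore
\[
 \dist(Z'-Z,L(Z))\leq C|Z'-Z|^{1+\alpha}.
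\]
Near $Z$, the projection of $S$ on $L(Z)$ is thus injective. Its image contains a neighbourhood of the projection of $Z$, since $u$ is non-orientable on the boundaries of small normal discs. So $S$ is locally a $C^{1,\alpha}$ graph with tangent spaces $L(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:reg}]
For (i), a diagonal argument gives $r_k\to0$ such that $|x_k-x|/r_k\to0$ and $u_k(x+r_k\,\cdot)$ converges to a planar disclination. Then Proposition~\ref{prop:C1} applies. To prove (ii), let $0\in\Sigma_*(u)$.

\emph{Step 1: straightening the singular set.} Fix an integer $N\geq2$ and $0<\beta<\eps/N$. We show that $S(u)$ is of class $C^N$ near $0$. By Proposition~\ref{prop:C1} with $\alpha=1-\beta$, near $0$ we may write $S(u)=\{(c(z),z)\}$, where $c\in C^{1,1-\beta}$, $c(0)=0$ and $\nabla c(0)=0$. Given a mollifier $\eta$, set
\[
 \bar c(y,z):=\int\eta(\zeta)\,c(z+|y|\zeta)\,\d\zeta,\qquad\Phi(y,z):=(y+\bar c(y,z),z).
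\]
The map $\Phi$ is a $C^1$ diffeomorphism near $0$, is smooth off the axis, and $\nabla\Phi(0)=\mathbf I$. Let $\vv:=\n\circ\Phi$, which is antiperiodic in $\theta$, and let $W:=(\vv,\rho\nabla\vv,\nabla\bar c)$.

The transformed currents $\tilde\J:=(\det\nabla\Phi)(\nabla\Phi)^{-1}\J\circ\Phi$ are divergence-free across the axis. They have the form $\rho^{1-p}\mathcal F(W)$ or $\rho^{-p}\mathcal F(W)$, where $\mathcal F$ is smooth near the closure of the range of $W$, by \eqref{grad}. Likewise, \eqref{EL} becomes a strongly elliptic system for $\vv$ of the form $\div(\rho^{1-p}\mathcal F_1(W))=\rho^{-p}\mathcal F_2(W)$.

We prove by induction on $j\leq N$ that, in a neighbourhood of $0$,
\begin{equation}\label{induction}
 |\nabla^l\partial_z^\gamma W|\leq C_l\,\rho^{-l-|\gamma|\beta}\qquad\text{for }|\gamma|\leq j\text{ and all }l .
\end{equation}
For $j=1$ this follows from \eqref{grad} and \eqref{tilt}, because $\partial_{z_i}\Phi(y,z)$ is within $C\rho^{1-\beta}$ of a tangent vector to $S(u)$ at $(c(z),z)$. For $j=N$ it implies that $\partial_z^\gamma\bar c$ converges uniformly as $\rho\to0$ for $|\gamma|\leq N$, so that $c\in C^N$.

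\emph{Step 2: the inductive step.} Assume \eqref{induction} for some $1\leq j<N$. Let $|\gamma|=j$ and $b:=(j+1)\beta<\eps$. Let $D_h$ be a difference quotient in a $z$-direction, and put $(\psi,\xi):=D_h\partial_z^\gamma(\vv,\bar c)$. For any smooth $\mathcal F$, the chain rule and \eqref{induction} give
\begin{equation}\label{chain}
 D_h\partial_z^\gamma\big(\mathcal F(W)\big)=\nabla\mathcal F(W)\,[\psi,\rho\nabla\psi,\nabla\xi]+O(\rho^{-b}),
\end{equation}
uniformly in $h$, and the $l$-th derivatives of the remainder are $O(\rho^{-b-l})$. In particular, $\vv\cdot\psi=O(\rho^{-b})$.

Let $q:=\rho^b(|\psi|+|\nabla\xi|)$. By \eqref{induction}, $q$ is bounded for each $h$, and $q\leq C/\rho$ uniformly in $h$. Moreover, if $q\leq M$ on a ball centred on the axis, with $M\geq1$, then on a smaller concentric ball
\begin{equation}\label{higher}
 |\nabla^l\psi|+|\nabla^{l+1}\xi|\leq C_lM\rho^{-b-l}.
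\end{equation}
Indeed, the trace of $\xi$ on the axis has $C^{1-b}$-seminorm at most $CM$, and $\xi$ is obtained from its trace by mollification. This gives the bound on $\xi$. The bound on $\psi$ follows from \eqref{chain} and interior Schauder estimates. Thus, to obtain \eqref{induction} for $j+1$, it is enough to find $R>0$ such that $\sup_{B_R}(R-|x|)q(x)$ stays bounded as $h\to0$.

If there is no such $R$, choose $R_k\to0$ and $h_k\to0$ for which the supremum diverges. Let $x_k=(y_k,z_k)$ attain at least half of it, and put $\rho_k:=|y_k|$ and $q_k:=q(x_k)$. Then $q_k\to\infty$. Also $(R_k-|x_k|)/\rho_k\to\infty$, because $q\leq C/\rho$. Rescale by $\rho_k$ about $(0,z_k)$, and consider
\[
 \rho_k^{b}\,q_k^{-1}\psi\qquad\text{and}\qquad\rho_k^{b-1}q_k^{-1}\big(\xi-\xi(0,z_k)\big).
\]
By Lemma~\ref{lem:flat}, we may assume that the rescaled $\vv$ converges to $\n_0$, while $\nabla\bar c\to0$. By \eqref{higher}, the two fields subconverge. Their limits, still called $(\psi,\xi)$, satisfy
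\[
 |\psi|+\rho|\nabla\psi|+|\nabla\xi|\leq C\rho^{-b},\qquad|\xi|\leq C|x|^{1-b},\qquad\psi\cdot\n_0=0 .
\]
Moreover $(\psi,\nabla\xi)\not\equiv0$, and $\xi$ is still obtained from its trace by mollification. The remainders in \eqref{chain} disappear in the limit. Since $p+b<2$, dominated convergence shows that the linearised currents $\tilde\J'[\psi,\xi]$ are divergence-free across the axis. By \eqref{flux}, their fluxes tend to zero as $\rho\to0$, as tempered distributions.

Set $V:=\psi-\xi\cdot\nabla_y\n_0$, and let $\J_0$ be the current of $\n_0$. Linearising the definition of $\tilde\J$, we find
\[
 \tilde\J'[\psi,\xi]-\J'[V]=(\div_y\xi)\J_0-(\J_0\cdot\nabla_y)\xi+(\xi\cdot\nabla_y)\J_0 .
\]
Since $\J_0^z=0$ and $\div_y\J_0=0$, the right-hand side is the rotated $y$-gradient of $\det(\xi,\J_0)$. So it is divergence-free and has no flux through circles. Hence $V$ is a balanced Jacobi field, and Lemma~\ref{lem:Liouville} gives $\psi=(\xi+a)\cdot\nabla_y\n_0$. Multiplying by $\rho$ and letting $\rho\to0$, we see that the trace of $\xi$ equals $-a$. So $\xi\equiv-a$ and $\psi\equiv0$, a contradiction. As $N$ and the base point were arbitrary, $\Sigma_*(u)$ is of class $C^\infty$.

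\emph{Step 3: uniqueness of the tangent map.} Restrict $\n$ to the normal plane $\{z=0\}$. By \eqref{tilt} with $\alpha=1/2$, the restriction solves the two-dimensional equation \eqref{EL} up to an error $O(\rho^{1/2-p})$, with corresponding bounds on derivatives. Let $V:=\rho\,\partial_\rho\n$. Taking the cross product of the equation with $\n$ and integrating over a disc gives
\[
 \int_0^{2\pi}|\rho\nabla_y\n|^{p-2}\,\n\times V\,\d\theta=O(\rho^{1/2}).
\]
We claim that $|V|\leq C\rho^s$ if $0<s<\min\{1/2,p-1\}$. If not, there are $\tau_k\to0$ such that $\sup|V|/\max\{\rho,\tau_k\}^s\to\infty$. Let $y_k$ attain at least half of the supremum. Then $y_k\to0$ and $|y_k|^{1/2}=o(|V(y_k)|)$. So, up to an isometry, $V(|y_k|\,\cdot)/|V(y_k)|$ subconverges to a non-zero, $z$-independent Jacobi field $V_*$ with
\[
 |V_*|\leq2\max\{1,\rho^s\},\qquad\int_0^{2\pi}\n_0\times V_*\,\d\theta=0 .
\]
The positive exponents $\nu-\eps/2$ are at least $p-1$. So the bound leaves only constant multiples of the modes with $\Lambda=0$, and the integral condition removes these. This contradiction proves the claim. Hence $\n(\rho,\theta,0)$ converges as $\rho\to0$. The limit determines the tangent map, which is independent of $z$.
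\end{proof}

\section{Three-dimensional tangent maps for $p$ close to two}\label{sect:cones}

Until the last proof of this section we take $d=3$, and all constants are independent of $p$.

\begin{theorem}\label{th:cones}
There is $p_0<2$ such that, for $p_0<p<2$, every cone $u$ on $\R^3$ either is a planar disclination, or satisfies $S(u)\subseteq\{0\}$ and $\Theta_u(0)<\Theta_0$.
\end{theorem}

For a cone $u$, let $\mathcal A:=S(u)\cap\SS^2$. By \ref{F3} and Lemma~\ref{lem:basic}, $\mathcal A\subseteq\Sigma_*(u)$. By Theorem~\ref{th:reg}, $\mathcal A$ is finite. Since $u$ is non-orientable around each point of $\mathcal A$, the number of these points is even.

We begin with a comparison inequality. Define
\[
 G(\mu):=\sum_{j\geq1}G_j\,\mu^{2j-2},\qquad G_j:=\frac{2}{2j-1}+\frac{2}{2j+1}=\frac{8j}{4j^2-1},
\]
and note that $G$ is integrable on $(0,1)$.

\begin{lemma}\label{lem:comp}
Let $u$ be a cone and let $U\subseteq\R^3$ be open. Let $v\in W^{1,p}_{\mathrm{loc}}(U,\PR)$ be of class $C^1$ in $U\setminus S(u)$, and orientable there along the same loops as $u$. Let $\mu\colon U\to[0,1]$ have compact support and be locally Lipschitz outside $S(u)$. Suppose that $K:=\{\mu=1\}$ is a ball or a solid cylinder. Then
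\[
 \int_K\big(|\nabla u|^p-|\nabla v|^p\big)\leq\int_{U\setminus K}\Big(G(\mu)|\nabla\mu|^2+\frac83\mu^2|\nabla v|^2\Big)^{p/2}.
\]
\end{lemma}

\begin{proof}
For $\n,\m\in\SS^2$ and $0\leq\mu<1$, put $\tau:=\n\cdot\m$, $q:=1+2\mu\tau+\mu^2$ and
\[
 T(\n,\m,\mu):=\mu\m+\frac{1-\mu^2}{q}(\n+\mu\m).
\]
As a function of $\n$, this is a M\"obius transformation of $\SS^2$ with conformal factor $(1-\mu^2)/q$. It is the identity for $\mu=0$. We set $T(\n,\m,1):=\m$. One computes $|\partial_\mu T|^2=4(1-\tau^2)/q^2$. Moving $\m$ with unit speed, within the plane of $\n,\m$ or normally to it, moves $T$ with speed $2\mu|\tau+\mu|/q$ or $2\mu(1+\mu\tau)/q$, respectively.

Let $\langle\cdot\rangle$ denote the mean over $\m\in\SS^2$, so that $\tau$ is uniformly distributed on $[-1,1]$. We have $\langle(1-\mu^2)^2q^{-2}\rangle=1$ and $\langle q^{-1}\rangle=\sum_{j\geq0}\mu^{2j}/(2j+1)$. Integrating by parts in $\tau$,
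\[
 \langle|\partial_\mu T|^2\rangle=2\mu^{-2}\big((1+\mu^2)\langle q^{-1}\rangle-1\big)=G(\mu).
\]
Since $(\tau+\mu)^2+(1+\mu\tau)^2=2q-(1+\mu^2)(1-\tau^2)$, the mean square speed of $T$ for a uniformly distributed unit velocity of $\m$ is
\[
 \mu^2\Big(4\langle q^{-1}\rangle-\frac{1+\mu^2}{2}G(\mu)\Big)\leq\frac83\mu^2 .
\]
Indeed, the bracket equals $8/3$ at $\mu=0$, and its coefficient of $\mu^{2j}$ is $\frac2{2j+1}-\frac1{2j-1}-\frac1{2j+3}<0$ for $j\geq1$.

The maps $u$ and $v$ lift to maps $\n$ and $\m$ on the same double cover of $U\setminus S(u)$, and $T$ is odd in $(\n,\m)$. So $u_R:=\pm T(\n,R\m,\mu)$ is well defined for each $R\in\mathrm{SO}(3)$. When we average $|\nabla u_R|^2$ over $R$, the mixed terms vanish. Those containing $R\nabla\m$ change sign under the half-turn about $R\m$, and the remaining one changes sign under the half-turn about $\n$. Hence, outside $K$, the average is at most
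\[
 |\nabla u|^2+G(\mu)|\nabla\mu|^2+\tfrac83\mu^2|\nabla v|^2 .
\]
In $K$ we have $|\nabla u_R|=|\nabla v|$.

The map $u_R$ is locally Lipschitz outside the closed set $S(u)\cup(\partial K\cap\{\n=-R\m\})$. By Fubini's theorem, this set is $\HH^2$-null for a.e.\ $R$. So, if the right-hand side of the claimed inequality is finite, $u_R$ is an admissible competitor for a.e.\ $R$. The lemma follows from minimality and from the concavity and subadditivity of $s\mapsto s^{p/2}$.
\end{proof}

We also need compactness as $p$ varies. Let $\n$ be a lifting of a minimiser on $B_1$ with $|\nabla\n|\leq L$. Since $p<2$, the system \eqref{EL} is uniformly monotone for bounded gradients, and difference quotients give $\n\in W^{2,2}_{\mathrm{loc}}$. Expanding \eqref{EL}, we find $|\Delta\n|\leq\eps|\nabla^2\n|+L^2$ a.e. For small $\eps$, the Calder\'on--Zygmund inequality and a Neumann series, which converges in both $L^2$ and $L^4$, yield
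\begin{equation}\label{uniform}
 \|\n\|_{W^{2,4}(B_{1/2})}\leq C(L).
\end{equation}
In particular, such maps are precompact in $C^1(B_{1/2})$ as $p\to2$.

The next lemma rules out crossings.

\begin{lemma}\label{lem:two}
If $p$ is close enough to $2$ and $u$ is a cone with $\mathcal A\neq\emptyset$, then
\begin{equation}\label{gradcone}
 |\nabla u(\omega)|\leq C/\dist(\omega,\mathcal A)\qquad\text{for }\omega\in\SS^2,
\end{equation}
and $\mathcal A$ consists of two points at angular distance greater than $2\pi/3$.
\end{lemma}

\begin{proof}
\emph{The gradient bound.} For each cone, $\dist(\cdot,\mathcal A)|\nabla u|$ is bounded on $\SS^2$, by \eqref{grad}. Suppose that its supremum diverges along a sequence with $p_k\to2$. Let $\omega_k$ attain at least half of it, and put $r_k:=1/|\nabla u_k(\omega_k)|\to0$. The maps $u_k(\omega_k+r_k\,\cdot)$ have uniformly bounded gradient on balls exhausting $\R^3$. By \eqref{uniform}, they subconverge in $C^1_{\mathrm{loc}}$ to a map $u_*$ with $|\nabla u_*(0)|=1$. By homogeneity, $u_*$ is invariant in one direction, say $z$.

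Apply Lemma~\ref{lem:comp} with $v$ constant and, in the rescaled variables,
\[
 \mu=\min\{1,\ 1-\log\rho/\log R,\ L+1-|z|\}^+ .
\]
Let $k\to\infty$, divide by $L$ and let $L\to\infty$. We obtain $\int_{|y|<1}|\nabla u_*|^2\,\d y\leq C/\log R$ for all $R>1$, a contradiction.

\emph{Reconnection.} Let $a,b\in\mathcal A$ be a closest pair, at angular distance $\ell$, and suppose that $\ell\leq2\pi/3$. Put their midpoint at the north pole $\mathsf N$. Any other $a'\in\mathcal A$ satisfies
\[
 a'\cdot\mathsf N\leq\frac{\cos\ell}{\cos(\ell/2)}\leq\cos(3\ell/4).
\]
The last inequality is clear for $\ell\geq\pi/2$, and otherwise follows because $-s^{-2}\log\cos s$ is increasing. Let $D$ be the cap of radius $\varrho:=5\ell/8$ about $\mathsf N$. Then $D\cap\mathcal A=\{a,b\}$, $\dist(\partial D,\mathcal A)\geq\ell/8$ and $\cos\varrho>1/4$.

The loop $u_{|\partial D}$, parametrised by $\theta$, is orientable. By \eqref{gradcone} its Lipschitz constant is bounded, so its lifting misses a cap of definite size in $\SS^2$. Therefore it extends to a map $H$ on the unit disc with bounded Lipschitz constant. We set $H(y):=H(y/|y|)$ for $|y|>1$.

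Let $\tau:=1/8$ and $P:=\tau\mathsf N$. Consider the convex sector $U$ and its subset $U'$ given by
\[
 U:=\{s\omega\colon0<s<1,\ \omega\in D\},\qquad U':=\{P+s(\omega-P)\colon0<s<1,\ \omega\in D\}.
\]
On $U'$ define $w(P+s(\omega-P)):=u(\omega)$. The volume element is $s^2(1-P\cdot\omega)\,\d s\,\d\omega$, and
\[
 |\nabla w|\leq\frac{|\omega-P|}{s(1-P\cdot\omega)}|\nabla u(\omega)| .
\]
Since $|\omega-P|\geq1-P\cdot\omega$ and $P\cdot\omega\geq2\tau^2$ on $D$,
\begin{equation}\label{gain}
 \int_{U'}|\nabla w|^p\leq\frac1{3-p}\int_D|\nabla u|^p\,\frac{|\omega-P|^2}{1-P\cdot\omega}\leq(1-\tau^2)\int_U|\nabla u|^p .
\end{equation}
On $U\setminus U'$ define
\[
 w(y,z):=H\Big(\frac{y}{\min\{z,\tau-z\}\tan\varrho}\Big)\ \text{ if }z<\tau,\qquad w(y,z):=H\Big(\frac y{|y|}\Big)\ \text{ if }z\geq\tau .
\]
The two definitions agree on the lateral boundary of $U'$, and $w=u$ on $\partial U$. On $U\setminus U'$ we have $(z-\tau)\tan\varrho\leq|y|\leq C\varrho$, and hence
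\[
 |\nabla w|\leq\frac{C}{|y|+\varrho\min\{z,|z-\tau|\}} .
\]
Thus $\int_{U\setminus U'}|\nabla w|^2\leq C$, and $\int_{U\setminus U'}|\nabla w|^p\leq C\varrho^\eps$ by H\"older's inequality. Minimality and \eqref{gain} now give $\int_D|\nabla u|^p\leq C\varrho^\eps$.

On the other hand, each circle of radius $s<\ell/8$ about $a$ is mapped to a non-contractible loop, which has length at least $\pi$. So
\[
 \int_D|\nabla u|^p\geq\int_0^{\ell/8}\pi^p(2\pi s)^{1-p}\,\d s\geq\frac{\varrho^\eps}{C\eps},
\]
a contradiction for small $\eps$. Hence $\ell>2\pi/3$. Among any three points of $\SS^2$, two are at distance at most $2\pi/3$. So $\mathcal A$ has exactly two points.
\end{proof}

The last ingredient is an energy gap for the limit problem.

\begin{prop}\label{prop:gap}
Let $\n\colon\R^2\to\SS^2$ be a harmonic map with bounded gradient and $\n(t,\theta+2\pi)=-\n(t,\theta)$. Suppose that
\[
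 |\n_\theta|^2-|\n_t|^2=\frac14,\qquad\n_t\cdot\n_\theta=0,\qquad\int_0^{2\pi}\n\times\n_t\,\d\theta=0,
\]
and that $\n_t\to0$ uniformly as $|t|\to\infty$. Then either $\n_t\equiv0$, or
\[
 E(\n):=\int_\R\int_0^{2\pi}\Big(|\nabla\n|^2-\frac14\Big)\d\theta\,\d t\geq16\sqrt2\,\pi .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the linear system.} In this proof, $x:=\theta/2$ and $y:=t/2$. Let $\e_1:=\n_x/|\n_x|$ and $\e_2:=\n\times\e_1$. There is a smooth, bounded function $w$ such that
\[
 \n_x=\cosh w\,\e_1,\qquad\n_y=\sinh w\,\e_2,\qquad w(x+\pi,y)=-w(x,y),
\]
and $E(\n)=\int_\R\int_0^{2\pi}\sinh^2w\,\d x\,\d y$. For $c\geq1$ and $\sigma:=\sqrt{c^2-1}$, consider the following system for $\Psi=(f,g,X,Y)\in\R^4$:
\begin{equation}\label{Lax}
\begin{aligned}
 f_x&=\sigma X\sinh w, & f_y&=\sigma Y\cosh w,\\
 g_x&=cX\cosh w, & g_y&=cY\sinh w,\\
 X_x&=-w_yY+\sigma f\sinh w-cg\cosh w,\quad & X_y&=w_xY,\\
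 Y_x&=w_yX, & Y_y&=-w_xX+\sigma f\cosh w-cg\sinh w .
\end{aligned}
\end{equation}
It preserves the Lorentz form $\langle\Psi,\Psi\rangle=f^2-g^2-X^2-Y^2$. For every $c$, its compatibility condition is
\begin{equation}\label{sG}
 \Delta w+\sinh w\cosh w=0 .
\end{equation}
The harmonic map equation and $\n_{xy}=\n_{yx}$ show that $(0,\n\cdot a,\e_1\cdot a,\e_2\cdot a)$ solves \eqref{Lax} with $c=1$, for each $a\in\R^3$. So \eqref{sG} holds, and \eqref{Lax} has a four-dimensional space of solutions for every $c$. By \eqref{sG}, both $w$ and $\nabla w$ tend to zero as $|y|\to\infty$. For $w=0$, the solutions are
\begin{equation}\label{vacuum}
 f\pm Y=a_\pm e^{\pm\sigma y},\qquad g+iX=a_0e^{-icx}.
\end{equation}

\emph{Step 2: if $w\not\equiv0$, then for some odd integer $c\geq3$ not all solutions are $2\pi$-periodic in $x$.} Let $m(s):=\sup_{y\leq s}|w|$. We first show that $m$ cannot decay faster than every exponential as $s\to-\infty$. If it did, $e^{-\tau y}w$ would belong to $W^{2,2}((0,2\pi)\times\R)$ for every $\tau>0$. For $\tau$ an even integer and $j$ odd, $|(\tau+i\zeta)^2-j^2|\geq\tau$ for all real $\zeta$. Plancherel's theorem and \eqref{sG} would then give
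\[
 \tau\|e^{-\tau y}w\|_{L^2}\leq\|e^{-\tau y}\Delta w\|_{L^2}\leq C\|e^{-\tau y}w\|_{L^2},
\]
and so $w\equiv0$.

Hence there are $y_k\to-\infty$ with $0<m(y_k+1)\leq Cm(y_k)$. After decreasing $y_k$, we may also assume that $m(y_k)=\max|w(\cdot,y_k)|$. By interior estimates, $\sinh w(\cdot,y_k)/m(y_k)$ subconverges uniformly to a function $w_*\neq0$ with $w_*(x+\pi)=-w_*(x)$. Choose an odd $c\geq1$ such that $\int_0^{2\pi}w_*e^{icx}\,\d x\neq0$. By \eqref{vacuum} and continuous dependence on the coefficients, for large $k$ some solution of \eqref{Lax} satisfies
\[
 \int_0^{2\pi}X\sinh w\,\d x\neq0\qquad\text{at }y=y_k .
\]
For $c=1$ this is impossible, because then $X=\e_1\cdot a$, and $\sinh w\,\e_1=-\n\times\n_y$ has mean zero. So $c\geq3$, and the equation for $f_x$ shows that this solution is not periodic.

\emph{Step 3: a decaying solution.} Fix this value of $c$. Let $M(x,y)\in\mathrm{SO}^+(1,3)$ be the matrix that sends $\Psi(x,y)$ to $\Psi(x+2\pi,y)$. These matrices are conjugate to one another by the fundamental solution, and $M\neq\mathbf I$. Since $c$ is an integer, $M\to\mathbf I$ as $|y|\to\infty$, by \eqref{vacuum}. So $M$ is unipotent, that is, a null rotation. Consequently $(M(0,0)-\mathbf I)^2=\pm\Psi_0\langle\Psi_0,\cdot\rangle$ for a non-zero null vector $\Psi_0$ fixed by $M(0,0)$.

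The solution with $\Psi(0,0)=\Psi_0$ is periodic in $x$, and $(M-\mathbf I)^2=\pm\Psi\langle\Psi,\cdot\rangle$ everywhere. Hence $\Psi\to0$ as $|y|\to\infty$. We may assume that $f>0$, and we have $f^2=g^2+X^2+Y^2$.

Choose $y_k^+\to+\infty$ such that the maximum $f_k$ of $f$ on $\{y\geq y_k^+\}$ is attained at $y=y_k^+$. Then $\Psi(\cdot,y_k^++\cdot)/f_k$ subconverges to a non-zero null solution \eqref{vacuum} that is bounded for $y\geq0$. For this solution $a_+=0$, and hence $|a_0|^2=a_+a_-=0$. The same argument applies at $-\infty$. We obtain $y_k^\pm\to\pm\infty$ such that
\begin{equation}\label{ends}
 Y/f\to\mp1,\qquad g/f\to0\qquad\text{uniformly on }\{y=y_k^\pm\}.
\end{equation}

\emph{Step 4: the energy bound.} Set $A:=f/\sigma+g/c$ and $B:=f/\sigma-g/c$. Both are positive, since $|g|\leq f$ and $\sigma<c$. From \eqref{Lax},
\[
\begin{aligned}
 \nabla A&=e^{w}(X,Y), & \Delta A&=e^{2w}(\sigma f-cg),\\
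 \nabla B&=e^{-w}(-X,Y),\qquad & \Delta B&=e^{-2w}(\sigma f+cg).
\end{aligned}
\]
Using $X^2+Y^2=f^2-g^2$, we find
\[
 \Delta\log A=\tfrac14e^{2w}(B^2/A^2-1),\qquad\Delta\log B=\tfrac14e^{-2w}(A^2/B^2-1).
\]
With $\tilde w:=w+\log(B/A)$, this gives
\[
 \Delta\log(AB)=\sinh^2\tilde w-\sinh^2w\geq-\sinh^2w .
\]
By \eqref{ends}, $\partial_y\log(AB)\to\mp2\sigma$ on $\{y=y_k^\pm\}$. Integrating over $(0,2\pi)\times(y_k^-,y_k^+)$ yields $E(\n)\geq8\pi\sigma\geq8\pi\sqrt8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cones}]
If $\mathcal A=\emptyset$, apply Lemma~\ref{lem:comp} with $v$ constant and $\mu=\min\{1,2-|x|\}^+$. This gives $\Theta_u(0)\leq C$, whereas $\Theta_0\to\infty$ as $p\to2$. It remains to consider cones $u_k$ with $\mathcal A\neq\emptyset$ and exponents $p_k\to2$, and to show that they are planar for large $k$. We omit the index $k$ from $p$, $\eps$ and from the quantities $\beta$, $\lambda$ below.

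\emph{Step 1: cylindrical coordinates.} By Lemma~\ref{lem:two}, after a rotation $\mathcal A=\{(\beta,0,\pm\sqrt{1-\beta^2})\}$ with $0\leq\beta<1/2$. Parametrise $\SS^2\setminus\mathcal A$ conformally by
\[
 \omega(t,\theta)=\frac{\big(\cos\theta+\beta\cosh t,\ \sqrt{1-\beta^2}\sin\theta,\ \sqrt{1-\beta^2}\sinh t\big)}{\cosh t+\beta\cos\theta}.
\]
The conformal factor is $\lambda=\sqrt{1-\beta^2}/(\cosh t+\beta\cos\theta)$. Write $u_k\circ\omega=\pm\n_k$. The map $\n_k$ is antiperiodic in $\theta$ and is a critical point of $\int\lambda^\eps|\nabla\n|^p\,\d t\,\d\theta$, so that
\begin{equation}\label{ELcyl}
 \div(|\nabla\n_k|^{p-2}\nabla\n_k)+\eps|\nabla\n_k|^{p-2}\nabla\log\lambda\cdot\nabla\n_k+|\nabla\n_k|^p\,\n_k=0 .
\end{equation}
By \eqref{gradcone} and \eqref{uniform}, $\n_k$ is bounded in $W^{2,4}$ on strips of unit length, uniformly in $k$ and in the strip. By antiperiodicity,
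\begin{equation}\label{circle}
 \int_0^{2\pi}|\nabla\n_k|^p\,\d\theta\geq2\pi\,2^{-p}\qquad\text{for all }t .
\end{equation}

We record three conservation laws. First, testing the second field in \eqref{currents} with a radial function gives $\int_{\SS^2}|\nabla u_k|^p\,\omega=0$. The first component of this identity reads
\[
 \beta\int\lambda^\eps|\nabla\n_k|^p=-\int\lambda^\eps|\nabla\n_k|^p\,\frac{(1-\beta^2)\cos\theta}{\cosh t+\beta\cos\theta}.
\]
By \eqref{circle}, the left-hand side is at least $\beta/(C\eps)$. Since $\cos\theta$ has mean zero, the right-hand side is at most $C(\beta+\sup_t\osc_\theta|\nabla\n_k|)$. Hence
\begin{equation}\label{beta}
 \beta\leq C\eps\sup_t\osc_\theta|\nabla\n_k|\leq C\eps .
\end{equation}
Second, \eqref{ELcyl} shows that the following integral is independent of $t$. It tends to zero as $t\to\infty$, so
\begin{equation}\label{torque}
 \int_0^{2\pi}\lambda^\eps|\nabla\n_k|^{p-2}\,\n_k\times\partial_t\n_k\,\d\theta=0 .
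\end{equation}
Third, multiply \eqref{ELcyl} by $\lambda^\eps\partial_t\n_k$ and integrate. For $s\geq0$ we get
\begin{equation}\label{Poho}
\begin{split}
 \int_{\{t=s\}}\lambda^\eps\big(|\nabla\n_k|^p-p|\nabla\n_k|^{p-2}|\partial_t\n_k|^2\big)\,\d\theta
 &=\int_{\{t>s\}}(-\partial_t\lambda^\eps)|\nabla\n_k|^p\\
 &\geq(1+o(1))\,2\pi\,2^{-p}\sech^\eps s .
\end{split}
\end{equation}
Here we used \eqref{circle} and $\partial_t\lambda^\eps=(1+o(1))\,\partial_t\sech^\eps t$, which holds uniformly because $\beta\to0$. The same lower bound holds for $s\leq0$.

For any sequence $t_k$, the translates $\n_k(t_k+\cdot,\cdot)$ subconverge in $C^1_{\mathrm{loc}}$ to an antiperiodic harmonic map $\n$ with bounded gradient. Its Hopf differential is bounded and holomorphic, so
\[
 H_1:=|\n_\theta|^2-|\n_t|^2\qquad\text{and}\qquad H_2:=\n_t\cdot\n_\theta
\]
are constant. Dividing \eqref{torque} and \eqref{Poho} by $\sech^\eps t_k$ and passing to the limit, we obtain $\int_0^{2\pi}\n\times\n_t\,\d\theta=0$ and $H_1\geq1/4$.

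\emph{Step 2: if $|t_k|\to\infty$, then $H_1=1/4$ and $\n_t\equiv0$.} Rescale $u_k$ by $2e^{-|t_k|}$ about the corresponding point of $\mathcal A$. The rescaled maps converge in $C^1_{\mathrm{loc}}$, off a line, to the product of $\pm\n$ (in logarithmic polar coordinates) with that line. Minimality under smooth perturbations supported off the line passes to the limit. A long cut-off along the line then shows that
\[
 \int|\nabla V|^2-|\nabla\n|^2|V|^2\geq0
\]
for all antiperiodic tangent fields $V$ with compact support in $t$.

The field $U:=\n\times\n_\theta$ is periodic, and the harmonic map equation gives
\[
 U\cdot\Delta U+|\nabla\n|^2|U|^2=H_1|\n_\theta|^2+2H_2^2 .
\]
Taking $V=hU$ with $h$ antiperiodic, we obtain
\[
 Q(h):=\int|\n_\theta|^2\big(|\nabla h|^2-H_1h^2\big)-2H_2^2h^2\geq0 .
\]
Let $h_1:=\cos(\theta/2)$ and $h_2:=\sin(\theta/2)$. Let $\eta_R(t)$ be a cut-off, equal to $1$ on $[-R,R]$, with $\int\eta_R'^2\leq C/R$. Then
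\[
 Q(\eta_Rh_1)+Q(\eta_Rh_2)=\int|\n_\theta|^2\Big(\eta_R'^2-\big(H_1-\tfrac14\big)\eta_R^2\Big)-2H_2^2\eta_R^2 .
\]
It follows that $H_1=1/4$, $H_2=0$ and $Q(\eta_Rh_i)\to0$. By the Cauchy--Schwarz inequality for $Q$, both $h_i$ solve $\div(|\n_\theta|^2\nabla h)+\frac14|\n_\theta|^2h=0$. This means that $|\n_\theta|$, and hence $|\n_t|$, is independent of $\theta$. The antiperiodic function $\n_t\cdot U$ vanishes somewhere on each circle, and there $\n_t=0$, because $\n_t\perp\n_\theta\neq0$. So $\n_t\equiv0$.

\emph{Step 3: the same holds if $t_k$ is bounded.} We may take $t_k=0$. By a diagonal argument, every limit of translates of $\n$ at infinity is one of the limits in Step~2. So $\n$ satisfies the assumptions of Proposition~\ref{prop:gap}, and it is enough to prove that $E(\n)<16\sqrt2\,\pi$.

Define $\phi\in(0,\pi)$ by $\cos\phi=\tanh t$, and let $r:=|x|$. As $\beta\to0$, the coordinates $(r,\phi,\theta)$ differ from the standard spherical ones by a bi-Lipschitz map whose constants tend to $1$. Let $v:=\pm(\cos(\theta/2),\sin(\theta/2),0)$ and
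\[
 \mu:=\min\{1,r^{-\gamma(\phi)}\},\qquad\gamma:=\frac{1+s}{2s},\qquad s(\phi):=\frac{10}{3I}\sqrt{\sin\phi},\qquad I:=\int_0^\pi\frac{\d\phi}{\sqrt{\sin\phi}} .
\]
We apply Lemma~\ref{lem:comp} to $u_k$, after cutting $\mu$ off at a large radius. The left-hand side is
\[
 \frac1{3-p}\int\lambda^\eps\big(|\nabla\n_k|^p-2^{-p}\big)\,\d t\,\d\theta .
\]
Replacing $\lambda$ by $\sqrt{1-\beta^2}\sech t$ changes this by $O(\eps)$. After that, each circle contributes a non-negative amount, by \eqref{circle}, and Fatou's lemma applies. We let $k\to\infty$ and then remove the cut-off, which is possible because $\inf\gamma>1/2$. We obtain
\begin{equation}\label{upper}
 E(\n)\leq\int_{\{r>1\}}\Big(G(\mu)|\nabla\mu|^2+\frac{2\mu^2}{3r^2\sin^2\phi}\Big)\,\d x .
\end{equation}

To estimate the right-hand side, put
\[
 k_j:=\int_1^\infty r^{-2j\gamma}\,\d r=\frac{s}{j+(j-1)s},\qquad\text{so that}\qquad\int_1^\infty r^{-2j\gamma}\log^2r\,\d r=2k_j^3 .
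\]
The integral in $r$ in \eqref{upper} equals $\sum_jG_j(\gamma^2k_j+2\gamma'^2k_j^3)+2s/(3\sin^2\phi)$, and
\[
 \gamma^2k_j\leq\frac{1+s}{4sj}+\frac{1+s}{4j^2},\qquad2\gamma'^2k_j^3\leq\frac{s'^2}{2sj^3}.
\]
The sums that arise are
\[
 \sum_j\frac{G_j}{j}=4,\qquad S_2:=\sum_j\frac{G_j}{j^2}=16\log2-8<3.1,\qquad S_3:=\sum_j\frac{G_j}{j^3}=16-\frac{4\pi^2}3<2.9 .
\]
Since $\int_0^\pi\sin^{1/2}\phi\,\d\phi=4\pi/I$ and $\int_0^\pi\sin^{3/2}\phi\,\d\phi=I/3$, we conclude that
\[
\begin{split}
 \frac{E(\n)}{2\pi}&\leq\int_0^\pi\Big(1+\frac1s+\frac{S_2}4(1+s)+\frac{S_3\,s'^2}{2s}+\frac{2s}{3\sin^2\phi}\Big)\sin\phi\,\d\phi\\
 &=2+\frac{6\pi}5+\frac{S_2}2+\frac5{18}(S_2+S_3+8)\\
 &<2+3.77+1.55+3.89=11.21<8\sqrt2 .
\end{split}
\]

\emph{Step 4: rigidity.} By Steps~2 and~3, $m_k:=\sup|\partial_t\n_k|\to0$ and $|\partial_\theta\n_k|\to1/2$, uniformly on the whole cylinder. So \eqref{ELcyl} is uniformly elliptic, and all derivatives of $\n_k$ are uniformly bounded. Differentiate \eqref{ELcyl} in $t$. Then $\partial_t\n_k$ solves a linear elliptic system whose only source term is
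\[
 \eps|\nabla\n_k|^{p-2}(\partial_t\partial_\theta\log\lambda)\,\partial_\theta\n_k ,
\]
which is $O(\eps\beta)$ together with its derivatives. Hence $\|\partial_t\n_k\|_{C^3}\leq C(m_k+\beta)$. Taking the scalar product of \eqref{ELcyl} with $\partial_\theta\n_k$, we deduce that $\big|\partial_\theta|\nabla\n_k|\big|\leq C(m_k+\beta)$. Then \eqref{beta} gives $\beta\leq C\eps m_k$.

Suppose that $m_k>0$ along a subsequence. Translate in $t$ so that $|\partial_t\n_k|\geq m_k/2$ somewhere on $\{t=0\}$. Up to a subsequence and an isometry, $\n_k\to\n_0(\theta)$, and $\partial_t\n_k/m_k$ converges to a bounded field $g\,\e_1+f\,\e_2\neq0$. Here $g$ is periodic, $f$ is antiperiodic, and
\[
 \Delta g=0,\qquad\Delta f+f/4=0 .
\]
So $g$ is constant, and $f$ is a linear combination of $\cos(\theta/2)$ and $\sin(\theta/2)$ with constant coefficients. But \eqref{torque} gives $\int_0^{2\pi}(g\,\e_2-f\,\e_1)\,\d\theta=0$, whence $g=f=0$. This is a contradiction.

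Therefore $m_k=0$ and $\beta=0$ for large $k$. Then $u_k$ is invariant along the $z$-axis, and it is planar by Lemma~\ref{lem:basic}(i).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:alld}]
Part (i) of Theorem~\ref{th:alld}, and the dimension bound in part (ii), follow from Theorem~\ref{th:reg} and Lemma~\ref{lem:basic}.

Suppose that distinct points $x_k\in S(u)\setminus\Sigma_*(u)$ converge to $x\in\Omega$, and rescale about $x$ by $|x_k-x|$. A subsequence converges to a cone $v$, and the rescaled points converge to a unit vector $\omega\in S(v)$. By Theorem~\ref{th:reg}(i),
\begin{equation}\label{last}
 \omega\notin\Sigma_*(v).
\end{equation}
If $d=3$, this contradicts \ref{F3} and Lemma~\ref{lem:basic}(i). So (ii) is proved.

Now let $p>p_0$. A cone on $\R^d$ whose spine has dimension at least $d-3$ is the product of a three-dimensional cone with $\R^{d-3}$. Taking this product multiplies all densities by the same factor. By Theorem~\ref{th:cones}, such a cone is planar as soon as its density is at least $\Theta_0$.

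Since $\Theta_u\geq\Theta_0$ on $\Sigma(u)$, no tangent map at a point of $\Sigma(u)\setminus\Sigma_*(u)$ has a spine of dimension at least $d-3$. So this set is empty if $d=3$, and otherwise has dimension at most $d-4$, by \ref{F3}. If $d=4$ and the points $x_k$ above belong to $\Sigma(u)$, then $\Theta_v(\omega)\geq\Theta_0$ by \ref{F2}. The tangent maps of $v$ at $\omega$ have a non-trivial spine, so they are planar, in contradiction with \eqref{last}. This proves (iii). Theorem~\ref{th:main} is the case $d=3$.
\end{proof}

\end{document}
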